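\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{corollary}[claim]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Noisy XOR conjecture}
\theoremstyle{definition}
\newtheorem{remark}[claim]{Remark}

\def\eps{\varepsilon}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\reals{{\mathbb R}}
\def\ind{{\mathbb I}}
\def\de{{\rm d}}
\def\sign{{\rm sign}}
\def\Var{{\rm Var}}
\def\normal{{\sf N}}
\def\Par{{\sf P}_*}
\def\sG{{\sf G}}
\def\Greg{{\sf G}^{\sf reg}}
\def\MaxCut{{\sf MaxCut}}
\def\MinBis{{\sf MinBis}}
\def\In{{\sf In}}
\def\cM{{\mathcal M}}
\def\bx{{\boldsymbol x}}
\def\bg{{\boldsymbol g}}
\def\bv{{\boldsymbol v}}
\def\bz{{\boldsymbol z}}
\def\bZ{{\boldsymbol Z}}
\def\bY{{\boldsymbol Y}}
\def\bmu{{\boldsymbol \mu}}
\def\bsigma{{\boldsymbol \sigma}}
\def\ER{Erd\H{o}s-R\'enyi }

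\title{Noisy Parities and the Hardness of Certifying Cuts\\
in Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an \ER or random regular graph of large bounded degree $d$. Its maximum cut and minimum bisection have $n(d/4\pm\Par\sqrt{d/4}+o_d(\sqrt d))$ edges, where $\Par\approx0.763$ is the Parisi constant, and cuts of this size can be found efficiently. Semidefinite programming (SDP) certifies only the weaker bounds in which $\Par$ is replaced by $1$. We prove that a gap of this order is unavoidable for every efficient algorithm, under the standard conjecture that noisy $k$-XOR on $N$ variables is hard with polynomially fewer than $N^{k/2}$ equations. Namely, for a universal $\eps_*>0$ and all large $d$, the bounds with constant $\Par+\eps_*$ cannot be certified.

We next consider partitions into $r$ communities. Here the unavoidable gap diverges with $r$, and SDP is within a factor $10$ of the best efficient certificate.

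The proof is an average-case reduction with three ingredients: $(i)$ A transformation of noisy parities into noisy Hadamard constraints; $(ii)$ A message passing algorithm that leaves a fraction $\rho$ of the vertices unassigned at a cost $o(\rho)$; $(iii)$ A rewiring of the graph that preserves both its law and the run of this algorithm.
\end{abstract}

\section{Introduction and main results}

\subsection{Background}

Let $G$ be drawn from the \ER distribution $\sG(n,d/n)$, or from the uniform distribution $\Greg(n,d)$ on $d$-regular graphs. Write $\MaxCut(G)$ for the largest number of edges crossing a cut, and $\MinBis(G)$ for the smallest number crossing a bisection. Dembo, Montanari and Sen \cite{DMS17} proved that, with high probability,
\begin{align}
\frac1n\MaxCut(G)=\frac d4+\Par\sqrt{\frac d4}+o_d(\sqrt d)\,,\qquad
\frac1n\MinBis(G)=\frac d4-\Par\sqrt{\frac d4}+o_d(\sqrt d)\,,\label{eq:DMS}
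\end{align}
where $\Par\approx0.763$ is the ground state energy of the Sherrington-Kirkpatrick (SK) model. The term $d/4$ is achieved by a random partition, so all the interest lies in the coefficient of $\sqrt{d/4}$.

Two computational tasks go with Eq.~(\ref{eq:DMS}). The first is to \emph{find} a cut with coefficient close to $\Par$. Message passing algorithms do so if the SK model has no overlap gap \cite{Mon19,EMS23}, and this property has recently been established \cite{Lop26,Che26,OAI26a}.

The second task is to \emph{certify} that the graph at hand has no better cut. This is what a convex relaxation provides. Montanari and Sen \cite{MS16} showed that the basic SDP, applied to the centered adjacency matrix or to its negative, has value $n(2\sqrt d+o_d(\sqrt d))$. It therefore certifies the coefficient $1$, and misses the truth by a factor $1/\Par\approx1.31$. This leaves a basic question:

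\vspace{0.25cm}

\emph{Is the loss a defect of this relaxation, or must every efficient certificate lose a constant factor?}

\vspace{0.25cm}

The evidence for the second answer has been of two kinds. There are lower bounds for particular algorithms, such as levels of the sum-of-squares hierarchy \cite{MRX20}. There are also conjectures, supported by restricted lower bounds, stating that certain graphs with a planted cut look random up to a spectral threshold \cite{BBK21,KY24}. In this paper we derive a constant-factor loss, for all efficient algorithms, from an older hardness assumption. This assumption concerns linear equations modulo $2$, and involves no sharp constant.

\subsection{Main results (I): Maximum cut and minimum bisection}

Fix an even $k\ge6$ and $\eta\in(0,1/2)$. An instance of noisy $k$-XOR on $N$ variables is a list of $N^{k/2-1}$ pairs $(I,b_I)$, where the $I$ are independent uniformly random $k$-subsets of $[N]$. It is generated in one of two ways.
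\begin{description}
\item[{\sf Null:}] The $b_I$ are independent uniformly random signs.
\item[{\sf Planted:}] For a uniformly random $\bz\in\{+1,-1\}^N$, each $b_I$ equals $z_I\equiv\prod_{i\in I}z_i$ with probability $1-\eta$ and $-z_I$ otherwise, independently.
\end{description}
The known polynomial-time distinguishers need about $N^{k/2}$ equations.

\begin{conjecture}
For all fixed $k$ and $\eta$ as above, and every efficient algorithm, the probabilities of accepting a null instance and a planted instance differ by $o(1)$ as $N\to\infty$.
\end{conjecture}

This assumption is also called sparse LPN. It goes back to Feige \cite{Fei02} and Alekhnovich \cite{Ale03}; see \cite{FPV18,BRT25,BH26} for the threshold $N^{k/2}$.

We say that an algorithm \emph{certifies} a property of a random graph $G$ if it never accepts a graph that lacks the property, and its probability of accepting $G$ does not tend to zero. Our main result is the following. (The proof is in Appendix \ref{app:Main}.)

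\begin{theorem}\label{thm:Main}
There exist universal constants $\eps_*>0$ and $d_*$ such that the following holds under the noisy XOR conjecture. Fix $d\ge d_*$, and let $G\sim\sG(n,d/n)$ or $G\sim\Greg(n,d)$. Then no efficient algorithm certifies either of the bounds
\begin{align}
\frac1n\MaxCut(G)\le\frac d4+(\Par+\eps_*)\sqrt{\frac d4}\,,\qquad
\frac1n\MinBis(G)\ge\frac d4-(\Par+\eps_*)\sqrt{\frac d4}\,,\label{eq:Main}
\end{align}
although both hold with high probability.
\end{theorem}

In particular, every efficiently computable relaxation of these problems overestimates the coefficient $\Par$ by at least $\eps_*$, with high probability. A nearly optimal cut can be found, but its near optimality cannot be certified.

\begin{remark}
The underlying reduction is unconditional, see Theorem \ref{thm:Reduction}. A certifier at a single degree $d\ge d_*$ would distinguish noisy $k$-XOR with $N^{k/2-1}$ equations, for explicit parameters $k=\Theta(\sqrt d)$ and $\eta=\Theta(1/d)$.
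\end{remark}

\begin{remark}
Our $\eps_*$ is very small. We do not prove that the SDP coefficient $1$ is the best one that can be certified, which remains open.
\end{remark}

\subsection{Main results (II): Many communities}

For many communities we can locate the best certificate up to a universal factor. Let $\In_r(G)$ be the largest number of edges lying inside the parts of a partition of $[n]$ into $r$ equal parts, and define the normalized excess
\begin{align*}
\Delta_r(G)\equiv\frac{1}{n\sqrt d}\Big(\In_r(G)-\frac{nd}{2r}\Big)\,.
\end{align*}
For $G\sim\sG(n,d/n)$, a union bound gives $\Delta_r(G)\le\sqrt{(\log r)/r}+o_d(1)$ with high probability. The matrix with entries $1$ inside the parts and $-1/(r-1)$ across them is feasible for the SDP. Hence, by \cite{MS16}, the SDP certifies $\Delta_r(G)\le1-1/r+o_d(1)$.

\begin{theorem}\label{thm:Communities}
Assume the noisy XOR conjecture. For every even $r$ there is $d_*(r)$ such that, for $d\ge d_*(r)$ and $G\sim\sG(n,d/n)$, no efficient algorithm certifies that $\Delta_r(G)\le1/10$.
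\end{theorem}

Thus efficient certificates lose a factor at least of order $\sqrt{r/\log r}$, and none improves on the SDP by more than a factor $10$.

Section \ref{sec:Related} discusses earlier work, Section \ref{sec:Strategy} presents the reduction, and Section \ref{sec:Other} gives a consequence for testing. The appendices contain the proofs.

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$, and assume that $n$ is divisible by the number of parts. The symbols $O(\cdot)$, $o(\cdot)$, $\Theta(\cdot)$ in the proofs, and the words `with high probability', refer to $n\to\infty$ at fixed $d$. The symbol $o_d(\cdot)$ refers to a subsequent limit $d\to\infty$.

As is common in cryptography, \emph{efficient} means computable by randomized circuits of polynomial size. Real numbers are handled to polynomially many digits, which changes the laws below by $o(1)$ in total variation.

We encode a multigraph with $m$ edges by a word $\omega\in[n]^{2m}$. The positions $h\in[2m]$ are the half-edges, and $\omega(h)$ is the vertex of $h$. Positions $2i-1$ and $2i$ form an edge, and $\bar h$ denotes the partner of $h$. We use two random words.
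\begin{itemize}
\item In the \emph{Poisson model}, $m\sim{\rm Poisson}(nd/2)$ and the letters are independent and uniform.
\item In the \emph{regular model}, $\omega$ is uniform among the words containing each letter $d$ times.
\end{itemize}
In both models, permuting the positions of a word does not change its probability. For $\kappa\in\{+1,-1\}$ and $\bx\in\reals^n$ we let
\begin{align*}
H_\kappa(\bx;\omega)\equiv\kappa\sum_{i=1}^m x_{\omega(2i-1)}\,x_{\omega(2i)}\,.
\end{align*}
The cut defined by $\bx\in\{+1,-1\}^n$ has $(m-\kappa H_\kappa(\bx;\omega))/2$ edges. Thus $\kappa=-1$ corresponds to maximum cut and $\kappa=+1$ to minimum bisection.

\section{Further related literature}
\label{sec:Related}

Certification is hard whenever a good solution can be planted without an efficient observer noticing. Such `quiet' plantings were studied by Krzakala and Zdeborov\'a \cite{KZ09}. Bandeira, Kunisky and Wein \cite{BKW20} used this route for the SK model, under a conjecture on spiked Wishart matrices. The closest work on sparse graphs is that of Bandeira, Banks, Kunisky, Moore and Wein \cite{BBK21}, followed by Kunisky and Yu \cite{KY24}. These papers propose plantings that reach the spectral bound, and prove that restricted families of tests do not detect them. Their conjectures predict the sharp constant. Our planting gains less, but a reduction shows that it is quiet.

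Sum-of-squares lower bounds at the spectral value were proved in degree four for cuts of random regular graphs \cite{MRX20}, and in polynomial degree for the SK model \cite{GJJ20}. Worst-case hardness of maximum cut has recently been announced up to the Goemans-Williamson ratio \cite{OAI26b}. It gives no information on random graphs.

The noisy XOR conjecture is supported by statistical query and sum-of-squares lower bounds \cite{FPV18,KMOW17}. Its extension to arbitrary expanding systems of equations fails in some regimes \cite{BLRS26}. We use uniformly random systems only.

Several of our ingredients have precedents.
\begin{itemize}
\item Feige \cite{Fei02} turned random constraints into graphs with hidden dense parts, and deduced worst-case hardness of approximating minimum bisection. His graphs are not \ER graphs.
\item Pairwise independent constraints, of which the Hadamard constraint is the basic example, are central in \cite{BKS13,Cha16}. Their average-case hardness is taken as a hypothesis in \cite{BKS13}. We derive the case that we need from noisy XOR.
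\item Bresler and Harbuzova \cite{BH26} obtain reductions between XOR problems by combining equations with overlapping supports. Our first step is in the same spirit, with a larger pattern of overlaps.
\item Our message passing algorithm is that of Montanari \cite{Mon19} and El Alaoui, Montanari and Sellke \cite{EMS23}, stopped early and modified to have finitely many messages.
\item Resampling a graph given the local types of its edges is the idea behind the colored configuration model of Bordenave and Caputo \cite{BC15}.
\end{itemize}

\section{Proof strategy}
\label{sec:Strategy}

Theorem \ref{thm:Main} follows from the next statement, which uses no hardness assumption.

\begin{theorem}\label{thm:Reduction}
There exist universal constants $\rho>0$ and $d_*$ with the following property. Fix $d\ge d_*$, $\kappa\in\{+1,-1\}$, and either the Poisson or the regular model. Then, for suitable $k$, $\eta$ and $N=N(n)=n^{\Theta(1)}$, there is an efficient map from instances of noisy $k$-XOR to words $\omega'$ such that:
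\begin{enumerate}
\item[$(a)$] For a null instance, the law of $\omega'$ is within $o(1)$ of the chosen model in total variation.
\item[$(b)$] For a planted instance, with high probability, $\omega'$ has $nd/2+o(n)$ edges and a bisection $\bx$ with
\begin{align*}
H_\kappa(\bx;\omega')\ge\Big(\Par+\frac{\rho}{200}\Big)n\sqrt d\,.
\end{align*}
\end{enumerate}
\end{theorem}

A random graph already has very good cuts, and planting a hard instance directly (as we do for Theorem \ref{thm:Communities}) gives a cut that is far worse than these. We therefore add the hidden structure on top of a nearly optimal cut, in three steps.
\begin{description}
\item[Step 1: Combine.] We turn the XOR instance into a source of $L$-tuples of vertices, with $L$ of order $\sqrt d$. In the null case the entries are independent. In the planted case there is a hidden $\bsigma\in\{+1,-1\}^n$ that is constant on a fraction about $1/L$ of the tuples, instead of $2^{1-L}$.
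\item[Step 2: Optimize.] We sample a random graph and compute a partial cut. It leaves a set $U$ of about $\rho n$ vertices unassigned, and is within $o(\rho)\,n\sqrt d$ of the optimum as $\rho\to0$.
\item[Step 3: Rewire.] We use the tuples to redraw the edges going from the other vertices into $U$. In the null case the law of the graph is unchanged. In the planted case, we assign $U$ according to $\bsigma$. Then a number of vertices of order $\rho n$ have $L$ neighbors in $U$ that all oppose their current value. Flipping them gains an amount of order $\rho n\sqrt d$.
\end{description}

\subsection{From noisy parities to Hadamard tuples}

Let $L=2^p\ge4$, and index the coordinates of $\{+1,-1\}^L$ by $c\in\F_2^p$. A \emph{codeword} is a vector $((-1)^{\psi(c)})_c$ with $\psi:\F_2^p\to\F_2$ affine. The $2L$ codewords form a group. Two of them are constant, and the others have $L/2$ entries of each sign. Set
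\begin{align*}
k=12L-16\,,\qquad\eta=L^{-2}\,.
\end{align*}
Let $\pi$ be the law of a uniform codeword whose entries are flipped independently with probability $\eta$. It is invariant under a global change of sign. Its mass $\pi_0$ at the all-ones vector lies between $(1-\eta)^L/(2L)$ and $1/(2L)+\eta^{L/2}$, so that
\begin{align}
\lim_{L\to\infty}2L\pi_0=1\,.\label{eq:Pi0}
\end{align}

Fix a constant $\Lambda$. A \emph{request} is a tuple $\bmu=(\mu_c)_{c\in\F_2^p}$ of probability distributions on $[n]$ with $\mu_c(v)\le\Lambda/n$ for all $c$ and $v$. For $\bsigma\in\{+1,-1\}^n$, define two laws on $[n]^L$ by
\begin{align}
\bmu^{0}(\bv)=\prod_c\mu_c(v_c)\,,\qquad
\bmu^{\bsigma}(\bv)\propto\pi\big((\sigma_{v_c})_c\big)\prod_c\mu_c(v_c)\,.\label{eq:Tilt}
\end{align}

\begin{theorem}\label{thm:Sampler}
There exist $N=\Theta(n^{1/(6L-10)})$ and an efficient algorithm that, given a noisy $k$-XOR instance and a list of at most $\Lambda n$ requests, answers each request with a tuple in $[n]^L$. Up to an error $o(1)$ in total variation, uniformly over the list:
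\begin{enumerate}
\item[$(a)$] For a null instance, the answers are independent with laws $\bmu^0$.
\item[$(b)$] For a planted instance, there is a uniformly random $\bsigma$ given which the answers are independent with laws $\bmu^{\bsigma}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:Signs}
Our lists will involve only a bounded number of distinct distributions $\mu$. By Chebyshev's inequality, with high probability each of them satisfies $\sum_v\mu(v)\sigma_v=o(1)$. For such $\bsigma$, Eq.~(\ref{eq:Tilt}) shows that the signs $(\sigma_{v_c})_c$ of an answer have law $(1+o(1))\pi$. Given these signs, the entries are independent, and $v_c$ has the law $\mu_c$ conditioned on its sign.
\end{remark}

\subsection{Partial cuts from finite messages}

A \emph{step function} on a Euclidean space is a function that takes finitely many values and is constant on each cell of a finite rectangular grid. A \emph{scheme} consists of an integer $\ell$, odd step functions $\phi_j(Z_0,\dots,Z_j)$ for $0\le j<\ell$, and an odd function $f:\reals^{\ell+1}\to[-1,1]$ with bounded first and second derivatives.

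To run a scheme on a word $\omega$, give each vertex independent seeds $\zeta_v\sim\normal(0,1)$ and $\xi_v\sim{\rm Unif}[0,1]$. The message $\nu(h)=(\nu_0(h),\dots,\nu_{\ell-1}(h))$ is sent from $\omega(h)$ along the half-edge $h$. Start from $Z_0(v)=\zeta_v$, $Z_0(h)=\zeta_{\omega(h)}$, and set recursively
\begin{align}
\nu_j(h)&=\phi_j\big(Z_0(h),\dots,Z_j(h)\big)\,,\nonumber\\
Z_{j+1}(v)&=\frac{\kappa}{\sqrt d}\sum_{h:\,\omega(h)=v}\nu_j(\bar h)\,,\qquad
Z_{j+1}(h)=Z_{j+1}(\omega(h))-\frac{\kappa}{\sqrt d}\,\nu_j(\bar h)\,.\label{eq:MP}
\end{align}
A message depends only on the grid cell of a seed and on a bounded number of counts, so it can be evaluated exactly from a table of polynomial size. The output is
\begin{align*}
g_v=\sign f(\bZ(v))\cdot\ind\big\{\xi_v\le|f(\bZ(v))|\big\}\in\{+1,0,-1\}\,,\qquad U=\{v:\,g_v=0\}\,.
\end{align*}

\begin{theorem}\label{thm:Partial}
There exist $\rho\in(0,1/100)$ and a scheme, neither depending on $d$, such that in both models and for both values of $\kappa$, with high probability:
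\begin{enumerate}
\item[$(a)$] $H_\kappa(\bg;\omega)\ge(\Par-\rho/200-o_d(1))\,n\sqrt d$.
\item[$(b)$] $|U|=(\rho+o_d(1))n$ and $\sum_vg_v=o(n)$.
\item[$(c)$] All but $o_d(1)n$ vertices have at least $3\rho d/4$ edges to $U$.
\end{enumerate}
\end{theorem}

This is the only place where we use the absence of an overlap gap. The precise result, from the preprint \cite{Che26} (see also \cite{OAI26a}), is recalled in Appendix \ref{app:Partial}.

\subsection{Rewiring}
\label{sec:Rewire}

The \emph{type} of a half-edge $h$ is the pair $(\nu(h),\nu(\bar h))$. The number $K$ of possible types does not depend on $d$ or $n$.

Call $h$ \emph{eligible} if $\omega(h)$ lies in $U$ and has degree at most $2d$, and $\omega(\bar h)\notin U$. We refer to $\omega(\bar h)$ as the \emph{owner} of $h$. Let $\cM_\tau$ be the set of eligible half-edges of type $\tau$. From now on we keep only the types with $|\cM_\tau|\ge n$, and we call the elements of $\cM=\bigcup_\tau\cM_\tau$ \emph{movable}. A \emph{rearrangement} of $\omega$ is a word obtained by permuting the letters within each $\cM_\tau$.

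\begin{lemma}\label{lemma:Invariance}
For fixed seeds, a rearrangement of $\omega$ has the same messages, the same output $\bg$ and the same sets $\cM_\tau$ as $\omega$. If $\omega$ is drawn from either model, a uniformly random rearrangement of $\omega$ has the same law as $\omega$.
\end{lemma}

We can now describe the map of Theorem \ref{thm:Reduction}. Let $L$ be the power of two in $[4\sqrt d,8\sqrt d)$, and put $B=\lfloor\rho d/(2L)\rfloor$.
\begin{itemize}
\item[$(i)$] Sample $\omega$ and the seeds, and run the scheme of Theorem \ref{thm:Partial}. Define
\begin{align*}
D_\tau(v)=\big|\{h\in\cM_\tau:\,\omega(h)=v\}\big|\,,\qquad\mu_\tau(v)=\frac{D_\tau(v)}{|\cM_\tau|}\le\frac{2d}{n}\,.
\end{align*}
\item[$(ii)$] For each vertex that owns at least $BL$ movable half-edges, form $B$ disjoint \emph{blocks} of $L$ such half-edges.
\item[$(iii)$] For each block $(h_c)_c$, with types $(\tau_c)_c$, make the request $(\mu_{\tau_c})_c$ to the algorithm of Theorem \ref{thm:Sampler}, with $\Lambda=2d$. The answer gives a \emph{proposal} $v_h$ to each half-edge of the block. Every other $h\in\cM_\tau$ receives an independent proposal $v_h\sim\mu_\tau$.
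\item[$(iv)$] Give each vertex $v$ exactly $D_\tau(v)$ slots of type $\tau$. Among the half-edges of $\cM_\tau$ proposing $v$, accept a uniformly random subset of the largest size that fits. Match the rejected half-edges of each type uniformly at random to the vacant slots of that type. Output the resulting rearrangement $\omega'$.
\end{itemize}
Appendix \ref{app:Reduction} analyzes this procedure.

\section{Other results and open problems}
\label{sec:Other}

\subsection{Robust testing for two communities}

In the two-groups block model with edge probabilities $(d\pm\lambda\sqrt d)/n$, the planted bisection cuts about $n(d-\lambda\sqrt d)/4$ edges. For large $d$, SDP detects this model for every $\lambda>1$, which is statistically optimal \cite{MS16}. One may ask for a test that does not rely on the model at all. Call a test \emph{$\lambda$-robust} if it reports communities on every graph that has a bisection with at most $n(d-\lambda\sqrt d)/4$ crossing edges. Such tests face a computational gap already for two communities.

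\begin{corollary}
Let $2\Par<\lambda<2(\Par+\eps_*)$ and let $d$ be large enough. There is a $\lambda$-robust test whose false positive probability on $\sG(n,d/n)$ tends to $0$. Under the noisy XOR conjecture, this probability tends to $1$ for every efficient $\lambda$-robust test.
\end{corollary}
\begin{proof}
By Eq.~(\ref{eq:DMS}), computing $\MinBis(G)$ gives the first test. A $\lambda$-robust test can report no communities only if the second bound in Eq.~(\ref{eq:Main}) holds, so Theorem \ref{thm:Main} applies.
\end{proof}

\subsection{Open problems}

The main open problem is to raise $\Par+\eps_*$ to $1$ under an assumption of the same kind. Our reduction needs $d$ to be large and fixed, because the arity $k$ grows with $d$. It says nothing about cubic graphs or about the SK model itself. Finally, the graphs that we plant are not block models, so Theorem \ref{thm:Communities} does not establish the conjectured hardness of detecting a block model with many communities.

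\appendix

\section{Proofs of Theorem \ref{thm:Main} and Theorem \ref{thm:Communities} (main theorems)}
\label{app:Main}

\subsection{Proof of Theorem \ref{thm:Main}}

Let $\eps_*=\rho/300$. Suppose that an efficient algorithm certifies one of the bounds (\ref{eq:Main}), and choose $\kappa$ accordingly. Given an XOR instance, compute $\omega'$ by Theorem \ref{thm:Reduction} and turn it into a simple graph as follows.
\begin{itemize}
\item In the regular model, reject unless $\omega'$ is simple.
\item In the Poisson model, delete loops and merge parallel edges. Reject if this removes more than $\sqrt n$ edges.
\end{itemize}
Accept if the certifier accepts the resulting graph.

Consider a null instance. The regular model is simple with probability bounded away from zero, and then has law $\Greg(n,d)$. The Poisson model loses $O(1)$ edges in expectation, and the result has law $\sG(n,1-e^{-d/n})$, which is within $O(n^{-1/2})$ of $\sG(n,d/n)$ in total variation. So the acceptance probability does not tend to zero.

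For a planted instance, with high probability we either reject or obtain a graph that violates the bound, by Theorem \ref{thm:Reduction}.$(b)$. So the acceptance probability tends to zero. This contradicts the conjecture. The bounds hold with high probability for large $d$ by Eq.~(\ref{eq:DMS}). \qed

\subsection{Proof of Theorem \ref{thm:Communities}}

By the same argument, it suffices to map null instances to the Poisson model, and planted instances to multigraphs with $\Delta_r\ge0.105$ with high probability.

Split $[n]$ into $V_1$ and $V_2$, of sizes $n/3$ and $2n/3$, and split $V_1$ into equal classes $C_1,\dots,C_{r/2}$ (all up to rounding). In the Poisson model, each $u\in V_2$ has an independent number $K_{uj}\sim{\rm Poisson}(d|C_j|/n)$ of edges to $C_j$, with independent uniform endpoints. Let $L$ be the power of two for which $y\equiv d/(3L^2)\in(1/2,2]$, and set $B=\lfloor0.99\cdot2d/(3rL)\rfloor$.

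Sample the numbers $K_{uj}$. If $K_{uj}\ge BL$ for every $j$, which has probability $1-o_d(1)$, give $u$ exactly $B$ blocks of $L$ edges towards each class. Obtain the endpoints of each block from Theorem \ref{thm:Sampler}, with all $\mu_c$ uniform on that class. Sample all other edges as in the Poisson model. For a null instance this produces the Poisson model, up to $o(1)$.

For a planted instance, give $v\in C_j$ the color $(j,\sigma_v)$. If $\bsigma$ is constant on some blocks of $u\in V_2$, select one of these uniformly and give $u$ the color of its endpoints. Otherwise give $u$ a uniformly random color. By Remark \ref{rem:Signs} and Eq.~(\ref{eq:Pi0}), a block is selected with probability
\begin{align*}
q=1-(1-2\pi_0)^{rB/2}+o_d(1)=1-e^{-0.99y}+o_d(1)\,.
\end{align*}
Up to $o(1)$, the color $(j,s)$ of $u$ is uniform given the numbers $K_{u1},\dots,K_{u,r/2}$. By the sign symmetry of $\pi$, an edge from $u$ to $C_j$ outside the selected block has sign $s$ with probability $1/2+o(1)$. So the expected number of edges from $u$ to vertices of $V_1$ with its color is $d/(3r)+qL/2+o(1)$.

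Given $\bsigma$, these counts and colors are independent over $u$. The edges inside $V_1$ and inside $V_2$ are independent of the colors. By the law of large numbers, each color has $n/r+o(n)$ vertices, and the number of monochromatic edges is
\begin{align*}
\frac{nd}{2r}+\frac{nqL}{3}+o(n)=\frac{nd}{2r}+\Big(\frac{1-e^{-0.99y}}{3\sqrt{3y}}+o_d(1)\Big)n\sqrt d\,.
\end{align*}
The fraction is unimodal in $y$, and exceeds $0.106$ at $y=1/2$ and at $y=2$. Recoloring $o(n)$ vertices of bounded degree balances the partition at a cost $o(n)$. \qed

\section{Proof of Theorem \ref{thm:Sampler} (Hadamard tuples)}

Let $s=6(L-1)$. Then $k=(s-4)+s$, and the instance has $N^{s-3}$ equations. Let $N$ be the least even integer with $\binom{N/2}{s-4}\ge n$, so that $n=\Theta(N^{s-4})$. Fix distinct $(s-4)$-subsets $S_1,\dots,S_n$ of the first half of $[N]$.

Keep only the first ${\rm Poisson}(N^{s-3}/2)$ equations; with high probability there are that many. Call an $s$-subset $T$ of the second half of $[N]$ \emph{available} if a kept equation has support $S_v\cup T$ for some $v\in[n]$. In that case let $v(T)$ and $b(T)$ be the vertex and the right-hand side of the first such equation. The sets $T$ are available independently, with a common probability
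\begin{align*}
q=\Theta\big(N^{s-3}\cdot n/N^{k}\big)=\Theta(N^{-3})\,.
\end{align*}
Given the family of available sets, the vertices $v(T)$ are independent and uniform.

\subsection{Finding disjoint frames}

Choose pairwise disjoint $6$-subsets $Q_\psi$ of the second half of $[N]$, one for each non-constant affine function $\psi:\F_2^p\to\F_2$. The associated \emph{frame} is the tuple
\begin{align*}
T_c=\bigcup_{\psi:\,\psi(c)=1}Q_\psi\,,\qquad c\in\F_2^p\,.
\end{align*}
Exactly $L-1$ of the functions $\psi$ equal $1$ at $c$. For $c'\ne c$, exactly $L/2$ of them equal $1$ at $c'$ and $0$ at $c$. Hence
\begin{align}
|T_c|=s\,,\qquad|T_{c'}\setminus T_c|=3L\,.\label{eq:Frame}
\end{align}
For every $\bz$ we have $z_{T_c}=\prod_\psi(z_{Q_\psi})^{\psi(c)}$. Therefore \emph{the vector $(z_{T_c})_c$ is a codeword}. Call a frame \emph{complete} if its $L$ sets are available.

\begin{lemma}
With high probability, we can efficiently find $\lceil n\log n\rceil$ complete frames, no two of which have a set $T$ in common. The search looks only at which sets are available.
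\end{lemma}
\begin{proof}
Draw $J=\lceil2q^{-L}n\log n\rceil$ independent frames, choosing the sets $Q_\psi$ uniformly. This number is polynomial in $n$. Let $X$ count the complete frames, and let $Y$ count the ordered pairs of distinct draws that are both complete and have a set in common. Then $\E X=Jq^L=(2+o(1))n\log n$.

Each $T_c$ is a uniform $s$-subset of the second half. Each pair $(T_c,T_{c'})$ is uniform among the $\Theta(N^{s+3L})$ pairs satisfying (\ref{eq:Frame}). So two independent frames share a set with probability $O(N^{-s})$, and share at least two sets with probability $O(N^{-s-3L})$. Using $q^{-L}=O(N^{3L})$, we get
\begin{align*}
\E Y=J^2\cdot O\big(N^{-s}q^{2L-1}+N^{-s-3L}q^{L}\big)=(\E X)^2\cdot O(N^{3-s})=\E X\cdot O\Big(\frac{\log N}{N}\Big)\,.
\end{align*}
Two frames with no common set are both complete with probability $q^{2L}$, whence $\Var(X)\le\E X+\E Y$. With high probability, therefore, $X=(1+o(1))\E X$ and $Y=o(\E X)$. Discard every complete frame that shares a set with another one. At least $X-Y$ remain.
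\end{proof}

\subsection{Answering the requests}

Draw independent uniform signs $(r_v)_{v\in[n]}$. For each frame given by the lemma, draw a fresh uniform codeword $(a_c)_c$ and form the \emph{sample}
\begin{align*}
v_c=v(T_c)\,,\qquad\beta_c=a_c\,r_{v_c}\,b(T_c)\,,\qquad c\in\F_2^p\,.
\end{align*}
No equation is used twice, so all the vertices $v_c$ are independent and uniform. For a null instance, the $\beta_c$ are independent uniform signs.

For a planted instance, set $\sigma_v=r_vz_{S_v}$, which defines a uniformly random $\bsigma$. Then $\beta_c=\sigma_{v_c}\cdot a_cz_{T_c}\cdot e_c$, where $e_c$ is the noise of the equation. Since codewords form a group, $(a_cz_{T_c})_c$ is a uniform codeword independent of $\bz$, of $\bsigma$, of the vertices and of the other samples. Hence, given $\bsigma$, the samples are independent, and $(\beta_c\sigma_{v_c})_c$ has law $\pi$ given $\bv$.

We now use rejection sampling. Treat the requests in order. For the current request $\bmu$, read the next sample and return its tuple $\bv$ with probability
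\begin{align*}
\ind\{\beta_c=1\text{ for all }c\}\prod_c\frac{n\,\mu_c(v_c)}{\Lambda}\,.
\end{align*}
Repeat until a tuple is returned. Given $\bv$, the indicator has mean $2^{-L}$ in the null case, and $\pi((\sigma_{v_c})_c)$ in the planted case. With an unlimited supply of samples, the answers would thus have exactly the laws (\ref{eq:Tilt}). Each trial succeeds with probability at least $(\eta/\Lambda)^L$, so the expected number of samples needed is $O(n)$. The probability that $n\log n$ samples do not suffice is $o(1)$. \qed

\section{Proof of Theorem \ref{thm:Partial} (partial cuts)}
\label{app:Partial}

\subsection{The Parisi martingale}

For $\gamma:[0,1)\to[0,\infty)$ nondecreasing and integrable, let $\Phi$ solve
\begin{align*}
\partial_t\Phi+\tfrac12\big(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0\,,\qquad\Phi(1,x)=|x|\,.
\end{align*}
Let $W$ be a standard Brownian motion, and let $\de X_t=\gamma(t)\partial_x\Phi(t,X_t)\de t+\de W_t$ with $X_0=0$. We use the following known facts.
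\begin{itemize}
\item[(F1)] $\Par$ is the minimum over $\gamma$ of $\Phi(0,0)-\frac12\int_0^1t\gamma(t)\de t$ \cite{AC17}. From now on $\gamma$ is the minimizer.
\item[(F2)] $\Phi(t,\cdot)$ is even, convex and $1$-Lipschitz, and tends to $|\cdot|$ as $t\to1$. Its spatial derivatives are bounded and continuous on $[0,t]\times\reals$ for every $t<1$; see \cite{CHL18} and \cite[Section 3]{Che26}.
\item[(F3)] $\E\{\partial_x\Phi(t,X_t)^2\}=t$ for every $t$ in the support of $\de\gamma$ \cite[Proposition 3]{CHL18}.
\item[(F4)] $\gamma$ is smooth on $[0,1)$, and the support of $\de\gamma$ is all of $[0,1)$ \cite[Theorem 1.3]{Che26}.
\end{itemize}
Set $M_t=\partial_x\Phi(t,X_t)$ and $u_t=\partial_x^2\Phi(t,X_t)$. By It\^o's formula, $M_t=\int_0^tu_s\de W_s$ is a martingale in $[-1,1]$. By (F3) and (F4), $\E M_t^2=t$ and hence $\E u_t^2=1$ for all $t<1$. In particular the limit $M_1$ takes values in $\{+1,-1\}$. Replacing $W$ by $-W$ changes the sign of $M$ and leaves $u$ unchanged.

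The next lemma says that stopping at time $1-\delta$ costs much less than $\delta$.

\begin{lemma}\label{lemma:Stop}
For $\delta\in(0,1)$ and $t=1-\delta$,
\begin{align*}
\frac\delta2\le1-\E|M_t|\le\delta\,,\qquad\E\{M_tW_t\}\ge\Par-3^{1/4}\delta^{5/4}\,.
\end{align*}
\end{lemma}
\begin{proof}
The first claim follows from $(1-x^2)/2\le1-|x|\le1-x^2$ on $[-1,1]$.

It\^o's formula gives $\de\Phi(s,X_s)=\frac12\gamma(s)M_s^2\de s+M_s\de W_s$. With (F1), this yields $\E|X_1|=\Par+\int_0^1s\gamma(s)\de s$. By the convexity in (F2), $M_1=\sign(X_1)$ whenever $X_1\neq0$. So we also have
\begin{align*}
\E|X_1|=\E\{M_1X_1\}=\E\{M_1W_1\}+\int_0^1\gamma(s)\,\E\{M_1M_s\}\,\de s=\E\{M_1W_1\}+\int_0^1s\gamma(s)\,\de s\,.
\end{align*}
Thus $\E\{M_1W_1\}=\Par$.

Let $V=M_1-M_t$. We have $\E V^2=\delta$. Since $M_1$ is a sign with conditional mean $M_t$, we also have $\E|V|=\E\{1-M_t^2\}=\delta$. By H\"older's inequality, $\E|V|^{4/3}\le\delta$ and
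\begin{align*}
\Par-\E\{M_tW_t\}=\E\{V(W_1-W_t)\}\le\delta^{3/4}\,(3\delta^2)^{1/4}\,.&\qedhere
\end{align*}
\end{proof}

\subsection{Discretization}

Fix $\delta=1200^{-4}$ and $t=1-\delta$, so that $2\delta^{5/4}=\delta/600$. In this subsection $\bZ=(Z_0,\dots,Z_\ell)$ is a standard Gaussian vector, and $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma}\label{lemma:Scheme}
There is a scheme for which $\phi_0(\bZ),\dots,\phi_{\ell-1}(\bZ)$ are orthonormal, $\rho\equiv1-\E|f(\bZ)|$ lies in $[\delta/3,2\delta]$, and
\begin{align*}
e(f)\equiv\sum_{j=0}^{\ell-1}\E\{f(\bZ)\phi_j(\bZ)\}\,\E\{f(\bZ)Z_{j+1}\}\ge\Par-\frac{\rho}{200}\,.
\end{align*}
\end{lemma}
\begin{proof}
Take $\ell$ a power of two and $\Delta=t/\ell$, and realize $Z_j=(W_{(j+1)\Delta}-W_{j\Delta})/\sqrt\Delta$. The functions $a_j=\E\{u_{j\Delta}|Z_0,\dots,Z_{j-1}\}$ are even. By martingale convergence and the $L^2$ continuity of $u$,
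\begin{align}
\sum_{j=0}^{\ell-1}\int_{j\Delta}^{(j+1)\Delta}\|u_s-a_j\|^2\,\de s\label{eq:Error}
\end{align}
tends to zero as $\ell\to\infty$. Approximate each $a_j$ by a nonzero even step function, and normalize it so that $\|a_j\|=1$. Since $\|u_s\|=1$, normalizing at most doubles $\|u_s-a_j\|$. So (\ref{eq:Error}) can still be made arbitrarily small.

Let $\chi$ be an odd step function with $\|\chi(Z_0)\|=1$ and $\|\chi(Z_0)-Z_0\|$ small. Put $\phi_j=a_j\,\chi(Z_j)$. These step functions are odd and orthonormal. By It\^o's isometry, $\widehat M=\sqrt\Delta\sum_j\phi_j$ is arbitrarily close to $M_t$ in $L^2$. Clip $\widehat M$ to $[-1,1]$ and convolve it with a narrow Gaussian kernel. Since $|M_t|\le1$, this gives an admissible $f$ with $\|f-M_t\|$ arbitrarily small.

By Bessel's inequality,
\begin{align*}
\sum_j\big(\E\{f\phi_j\}-\sqrt\Delta\big)^2\le\|f-\widehat M\|^2\,,\qquad\sum_j\E\{fZ_{j+1}\}^2\le1\,.
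\end{align*}
Hence $|e(f)-\E\{f\cdot(W_{t+\Delta}-W_\Delta)\}|\le\|f-\widehat M\|$. We can therefore make $e(f)$ arbitrarily close to $\E\{M_tW_t\}$, and $\rho$ arbitrarily close to $1-\E|M_t|$. By Lemma \ref{lemma:Stop}, we obtain $\rho\in[\delta/3,2\delta]$ and $e(f)\ge\Par-2\delta^{5/4}\ge\Par-\rho/200$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Partial}}

We use the scheme of Lemma \ref{lemma:Scheme}. Both models converge locally in probability to a tree in which non-root vertices have ${\rm Poisson}(d)$, respectively $d-1$, children. The degrees have bounded second moment. The quantities in the theorem, divided by $n$, are averages of local functions of the seeded graph that are bounded by one plus the degree. So they converge in probability to their expectations on the tree, which we now compute.

Let $\bY$ have the law of $\bZ(h)$ on the tree. It is symmetric, because negating all the seeds $\zeta_v$ negates all the messages. For the same reason $\E g_v=0$.

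We claim that $\bY$ converges in law to a standard Gaussian vector as $d\to\infty$. Suppose this holds for $(Y_0,\dots,Y_j)$. The vector $(\phi_0(\bY),\dots,\phi_j(\bY))$ is bounded and centered. Its covariance tends to the identity, since step functions are continuous almost everywhere. By Eq.~(\ref{eq:MP}), $(Y_1,\dots,Y_{j+1})$ is $\kappa/\sqrt d$ times a sum of ${\rm Poisson}(d)$ or $d-1$ independent copies of this vector, and it is independent of $Y_0$. The central limit theorem completes the induction. The same argument applies to $\bZ(v)$, and $(b)$ follows.

For an edge $(u,v)$, the vectors $\bY$ and $\bY'$ on its two halves are independent. By Taylor's formula,
\begin{align}
f(\bZ(u))=f(\bY)+\frac{\kappa}{\sqrt d}\sum_{j=0}^{\ell-1}\partial_{j+1}f(\bY)\,\phi_j(\bY')+{\rm err}\,,\qquad|{\rm err}|\le\frac Cd\,,\label{eq:Taylor}
\end{align}
where $C$ depends only on the scheme. The symmetric formula holds for $v$. Multiply the two and use $\E f(\bY)=0$ to get
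\begin{align*}
\kappa\sqrt d\;\E\{g_ug_v\}=2\sum_j\E\{\partial_{j+1}f(\bY)\}\,\E\{f(\bY)\phi_j(\bY)\}+o_d(1)=2e(f)+o_d(1)\,.
\end{align*}
The last step uses the Gaussian limit and integration by parts. There are $nd/2+o(n)$ edges, which proves $(a)$.

Finally, a neighbor $v$ of the root lies in $U$ if and only if $\xi_v>|f(\bZ(v))|$, almost surely. By (\ref{eq:Taylor}), $f(\bZ(v))$ is uniformly within $o_d(1)$ of $f(\bY_v)$, where the $\bY_v$ are independent copies of $\bY$. By the law of large numbers, the root has $(\rho+o_d(1))d$ neighbors in $U$ with probability $1-o_d(1)$. This proves $(c)$. \qed

\section{Proof of Theorem \ref{thm:Reduction} (the reduction)}
\label{app:Reduction}

\subsection{Proof of Lemma \ref{lemma:Invariance}}

Let $\omega'=\omega\circ\varpi$, where $\varpi$ permutes each $\cM_\tau$ and fixes all other positions. Then $h$ and $\varpi(h)$ have the same type for every $h$. Use primes for quantities computed on $\omega'$, and suppose that $\nu'_i=\nu_i$ for all $i<j$. For such $i$,
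\begin{align*}
\sum_{h:\,\omega'(h)=v}\nu_i(\bar h)=\sum_{h:\,\omega(\varpi(h))=v}\nu_i\big(\overline{\varpi(h)}\big)=\sum_{h:\,\omega(h)=v}\nu_i(\bar h)\,.
\end{align*}
By Eq.~(\ref{eq:MP}), it follows that $Z'_i(v)=Z_i(v)$ and $Z'_i(h)=Z_i(\varpi(h))$ for all $i\le j$. Hence $\nu'_j(h)=\nu_j(\varpi(h))=\nu_j(h)$.

By induction, the messages and the vectors $\bZ(v)$ are unchanged. So are $\bg$, $U$ and the degrees, and therefore the sets $\cM_\tau$. For fixed seeds, being a rearrangement is thus an equivalence relation. All words in a class have the same probability, which gives the last claim. \qed

\subsection{Proof of Theorem \ref{thm:Reduction}.$(a)$}

Here and below we replace the answers by the ideal ones of Theorem \ref{thm:Sampler}, at a cost $o(1)$ in total variation. For a null instance, given $\omega$ and the seeds, the proposals are independent, and identically distributed within each $\cM_\tau$. Step $(iv)$ treats the elements of $\cM_\tau$ symmetrically. So the conditional law of $\omega'$ is invariant under permutations within the sets $\cM_\tau$, that is, $\omega'$ is a uniform rearrangement of $\omega$. Now apply Lemma \ref{lemma:Invariance}. \qed

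\subsection{Proof of Theorem \ref{thm:Reduction}.$(b)$}

Condition on $\omega$ and the seeds. We may assume the conclusions of Theorem \ref{thm:Partial}. We may also assume that there are $nd/2+o(n)$ edges and $o(n)$ loops, that $\sum_v\deg(v)^2=O(n)$, and that at most $n$ edges meet vertices of degree above $2d$.

At most $(K+1)n$ edges between $U$ and its complement then fail to have a movable half. By Theorem \ref{thm:Partial}.$(c)$, all but $o_d(1)n$ vertices outside $U$ own at least $\rho d/2\ge BL$ movable half-edges. Let $b_\tau$ be the number of half-edges of $\cM_\tau$ that lie in blocks. We conclude that
\begin{align}
\sum_\tau b_\tau=(1-\rho+o_d(1))\,nBL\,.\label{eq:Blocks}
\end{align}

Call an edge \emph{fixed} if neither half is movable. The vector $\bsigma$ is uniform, so by Chebyshev's inequality the following sums are $o(n)$ with high probability:
\begin{align}
\sum_{v\in U}\sigma_v\,,\qquad\sum_vD_\tau(v)\sigma_v\,,\qquad
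\sum_{\substack{(u,v)\text{ fixed}\\u\notin U,\ v\in U}}g_u\sigma_v\,,\qquad
\sum_{\substack{(v,v')\text{ fixed}\\v,v'\in U}}\sigma_v\sigma_{v'}\,.\label{eq:Sigma}
\end{align}
Condition on such a $\bsigma$ as well, and write $y_h=\sigma_{v_h}$ for the sign of a proposal. By Remark \ref{rem:Signs}, the signs on a block have law $(1+o(1))\pi$, and each remaining sign has mean $o(1)$. Different blocks and remaining half-edges are independent.

\paragraph{The cut.} Let $w=1-(1-\pi_0)^B$. By Eq.~(\ref{eq:Pi0}), $B\pi_0=(1+o_d(1))\rho d/(4L^2)$. Since $16d\le L^2<64d$, for large $d$ we have
\begin{align}
\rho/260\le w\le B\pi_0\le\rho\,.\label{eq:w}
\end{align}
If $u\notin U$ has blocks, set $t_u=-1$ when one of them has $y_h=-\kappa g_u$ on all its half-edges, and $t_u=+1$ otherwise. If $u\notin U$ has no blocks, draw an independent sign $t_u$, equal to $-1$ with probability $w$. The $t_u$ are independent with mean $1-2w+o(1)$. Define
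\begin{align*}
x_v=\sigma_v\quad(v\in U)\,,\qquad x_u=t_ug_u\quad(u\notin U)\,.
\end{align*}

\begin{lemma}\label{lemma:Fixed}
With high probability, $\sum_vx_v=o(n)$, and the fixed edges contribute $(1-2w)^2H_\kappa(\bg;\omega)+o(n)$ to $H_\kappa(\bx;\omega')$.
\end{lemma}
\begin{proof}
As functions of the $t_u$, both sums have variance $O(n)$. So we may replace each $t_u$ by $1-2w$ at a cost $o(n)$. The terms involving $U$ then add up to $o(n)$ by (\ref{eq:Sigma}). The remaining terms give $(1-2w)\sum_ug_u=o(n)$ and $(1-2w)^2H_\kappa(\bg;\omega)$ respectively.
\end{proof}

\begin{lemma}\label{lemma:Reject}
With high probability, the number $R$ of rejected proposals is at most $2n\sqrt{Kd}$.
\end{lemma}
\begin{proof}
Let $P_\tau(v)$ count the half-edges of $\cM_\tau$ that propose $v$, so that $R=\sum_{\tau,v}(P_\tau(v)-D_\tau(v))_+$. Since $\pi$ has uniform marginals, $\E P_\tau(v)=D_\tau(v)+o(1)$, uniformly in $v$. A given block proposes $v$ twice with probability $O(n^{-2})$, and so $\Var(P_\tau(v))\le D_\tau(v)+o(1)$. By Cauchy-Schwarz and $\sum_\tau D_\tau(v)\le2d$,
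\begin{align*}
\E R\le\sum_{\tau,v}\sqrt{D_\tau(v)}+o(n)\le n\sqrt{2Kd}+o(n)\,.
\end{align*}
Finally, $R$ is a function of $O(n)$ independent inputs, each of which can change it by at most $L$. Hence $\Var(R)=O(n)$.
\end{proof}

This bound is larger than the gain that we are after, so we cannot treat the rejected half-edges as errors. The next proof uses symmetry to show that they only dilute the signal.

\begin{lemma}\label{lemma:Movable}
Let $\theta=2\pi_0(1-\pi_0)^{B-1}$. With high probability, the edges with a movable half contribute at least $\theta(\sum_\tau b_\tau-2R)-o(n)$ to $H_\kappa(\bx;\omega')$.
\end{lemma}
\begin{proof}
For $h\in\cM$ with owner $u$, put $c_h=\kappa g_ut_u$ and $y'_h=\sigma_{\omega'(h)}$. The contribution is $\sum_{h\in\cM}c_hy'_h$.

We first consider the proposals. We have $\E\{c_hy_h\}=-2\kappa g_u\E\{y_h\ind(t_u=-1)\}+o(1)$. If $h$ is in no block, this is $o(1)$ by independence. If $h$ is in a block, condition on the other $B-1$ blocks of $u$. When one of them forces $t_u=-1$, the conditional mean of $y_h$ is $o(1)$. Otherwise $t_u=-1$ exactly when the block of $h$ is constantly $-\kappa g_u$, which has probability $\pi_0+o(1)$. Thus $\E\{c_hy_h\}=\theta+o(1)$. By independence across owners, with high probability,
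\begin{align}
\sum_{h\in\cM_\tau}c_hy_h=\theta\,b_\tau+o(n)\,,\qquad\sum_{h\in\cM_\tau}y_h=o(n)\,.\label{eq:Proposals}
\end{align}

Next split $\cM_\tau$ into two classes according to the value $s$ of $y_h$. Write the average of $y'_h$ over class $s$ as $\alpha_\tau+a_\tau s$, where $|a_\tau|\le1$. Condition on all the $y_h$ and $t_u$. By Remark \ref{rem:Signs}, the proposals are then independent, and identically distributed within each class. Since step $(iv)$ is symmetric, the $y'_h$ are exchangeable within each class. Given also the class averages, they are arranged uniformly at random in each class. The variance bound for sampling without replacement gives, with high probability,
\begin{align}
\sum_{h\in\cM_\tau}c_hy'_h=\sum_{h\in\cM_\tau}c_h(\alpha_\tau+a_\tau y_h)+o(n)\,.\label{eq:Exchange}
\end{align}

Because $\omega'$ is a rearrangement of $\omega$,
\begin{align*}
\alpha_\tau|\cM_\tau|+a_\tau\sum_{h\in\cM_\tau}y_h=\sum_{h\in\cM_\tau}y'_h=\sum_vD_\tau(v)\sigma_v=o(n)\,.
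\end{align*}
Together with (\ref{eq:Proposals}) and $|\cM_\tau|\ge n$, this gives $\alpha_\tau=o(1)$. Further, $y'_h=y_h$ unless $h$ is rejected, so
\begin{align*}
|\cM|-2R\le\sum_{h\in\cM}y_hy'_h=\sum_\tau a_\tau|\cM_\tau|+o(n)\,.
\end{align*}
Since $b_\tau\le|\cM_\tau|$ and $a_\tau\le1$, we deduce that $\sum_\tau(1-a_\tau)b_\tau\le2R+o(n)$. By (\ref{eq:Proposals}) and (\ref{eq:Exchange}), the contribution equals $\theta\sum_\tau a_\tau b_\tau+o(n)$, and the claim follows.
\end{proof}

\paragraph{Conclusion.} For large $d$ we have $\theta\le1/\sqrt d$. By Lemma \ref{lemma:Reject}, $\theta R\le2n\sqrt K=o_d(1)\,n\sqrt d$. By (\ref{eq:w}) and $L\ge4\sqrt d$,
\begin{align*}
\theta BL\ge2w(1-w)L\ge8w(1-\rho)\sqrt d\,.
\end{align*}
Combine Lemmas \ref{lemma:Fixed} and \ref{lemma:Movable} with Eq.~(\ref{eq:Blocks}) and Theorem \ref{thm:Partial}.$(a)$. With high probability,
\begin{align*}
\frac{H_\kappa(\bx;\omega')}{n\sqrt d}
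&\ge(1-2w)^2\Big(\Par-\frac{\rho}{200}\Big)+8(1-\rho)^2w-o_d(1)\\
&\ge\Par-\frac{\rho}{200}+3.8\,w-o_d(1)\ \ge\ \Par-\frac{\rho}{200}+\frac{\rho}{70}-o_d(1)\,,
\end{align*}
where we used $\Par\le1$, $\rho\le1/100$ and (\ref{eq:w}). Since $\sum_vx_v=o(n)$, flipping $o(n)$ vertices of bounded degree turns $\bx$ into a bisection, and changes $H_\kappa$ by $o(n)$. For $d$ large enough, this bisection has $H_\kappa\ge(\Par+\rho/200)\,n\sqrt d$. \qed

\end{document}
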